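\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dS}{\mathbb{S}^{n-1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\lu}{\underline{u}}
\newcommand{\uu}{\bar{u}}
\newcommand{\conv}{\operatorname{Conv}}
\newcommand{\dom}{\operatorname{dom}}
\numberwithin{equation}{section}

\begin{document}

\title[Constant $\s_k$ curvature with arbitrary data at infinity]
{Entire constant $\s_k$ curvature hypersurfaces in Minkowski space with arbitrary data at infinity}
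\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire spacelike hypersurfaces of constant $\s_k$ curvature in $\R^{n,1}$ for all $1\leq k\leq n$. We prove that every lower semicontinuous datum at infinity is attained by exactly one generalized solution. This solution is convex, and it is smooth away from the boundary of the regular domain defined by the datum. In particular, every entire admissible solution is convex and is determined by its asymptotics. We then give sharp conditions for smoothness. If the set $\F$ of lightlike directions is a domain with $C^1$ boundary, every perturbation $q\in C^1(\F)$ is attained by a smooth strictly convex solution. If $\F$ is a manifold with corners and $\F,q$ are $C^{1,1}$, a smooth solution exists if and only if the affine hull of $\F$ has dimension at least $k$ and every stratum has dimension at least $k/2-1$. For $k\geq3$, every closed set $\F$ carries a Lipschitz perturbation that no smooth solution attains.
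\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and $1\leq k\leq n$. We write $\R^{n,1}$ for $\R^{n+1}$ with the inner product
\[\langle X,Y\rangle=X_1Y_1+\cdots+X_nY_n-X_{n+1}Y_{n+1}.\]
An entire spacelike hypersurface is the graph $\M_u$ of a function $u:\R^n\to\R$ with $|Du|<1$. We consider the equation
\be\label{eq}
\s_k(\ka[\M_u])=\binom nk,\qquad \ka[\M_u]\in\Gamma_k:=\{\s_1>0,\dots,\s_k>0\},
\ee
where $\ka[\M_u]$ is the vector of principal curvatures and $\s_j$ is the $j$-th elementary symmetric polynomial. The second condition is called admissibility. It is automatic for convex solutions. A \emph{classical solution} is an entire spacelike $C^2$ solution of \eqref{eq}. Its \emph{lightlike directions} are the $\theta\in\dS$ with $u(r\theta)/r\to1$ as $r\to\infty$. Given a nonempty closed set $\F\subset\dS$ and $q\in C^0(\F)$, one looks for a solution such that
\be\label{asym}
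\begin{gathered}
\F\text{ is the set of lightlike directions of }u,\\
u(x)-|x|-q(x/|x|)\to0\quad\text{as }|x|\to\infty,\ x/|x|\in\F.
\end{gathered}
\ee

For $k=1$ this problem goes back to Treibergs \cite{Tre} and Choi--Treibergs \cite{CT}. Bonsante--Seppi--Smillie gave a full classification for $k=1$ in \cite{BSS2} and for $k=n=2$ in \cite{BSS1}. For $k=2$ and all $n$, Bayard--Seppi \cite{BSe} proved existence in every regular domain other than a wedge. They obtained uniqueness when the datum is continuous on all of $\dS$, and they left open whether solutions are convex.

Less is known for $k\geq3$. For $k=n$ there are existence results of Li \cite{Li}, Guan--Jian--Schoen \cite{GJS} and Bayard--Schn\"urer \cite{BS}; see also \cite{NS}. Bonsante--Fillastre \cite{BF} found cocompact data for which there is no smooth solution when $k=n\geq3$. For $k=n-1$, Ren--Wang--Xiao \cite{RWX} proved convexity under a bound on the principal curvatures. For general $k$, Wang--Xiao \cite{WX1} solved \eqref{eq}--\eqref{asym} when $\F=\dS$ and $q\in C^2$, and when $\F$ is a $C^{1,1}$ domain and $q=0$. In \cite{WX2} they treated $C^{1,1}$ domains with perturbations $q\in C^{2,1}(\dS)$ that vanish outside $\F$. They asked whether arbitrary $\F$ and $q\in C^0(\F)$ can be prescribed, and they raised the problem of uniqueness. We answer both questions.

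\subsection{Main results}
A \emph{datum} is a lower semicontinuous function $\vp:\dS\to\R\cup\{+\infty\}$ that is not identically $+\infty$. Set
\[\F_\vp=\{\vp<\infty\},\qquad V_\vp(x)=\max_{\theta\in\dS}\big(x\cdot\theta-\vp(\theta)\big),\qquad \D_\vp=\{x_{n+1}>V_\vp(x)\},\]
and let $d(\vp)$ be the dimension of the affine hull of $\F_\vp$ in $\R^n$. The sets $\D_\vp$ with $d(\vp)\geq1$ are the regular domains of \cite{BSS2,BSe}. For a $1$-Lipschitz function $u$ on $\R^n$ we put
\[\vp_u(\theta)=\lim_{r\to\infty}\big(r-u(r\theta)\big).\]
For a solution $u$, condition \eqref{asym} says that $\vp_u=-q$ on $\F$ and $\vp_u=+\infty$ elsewhere. A \emph{generalized solution} is a $1$-Lipschitz function on $\R^n$ that solves \eqref{eq} in the viscosity sense, with spacelike test functions. Section \ref{seccomp} gives the details.

\begin{theo}\label{thm1}
For every datum $\vp$ there is exactly one generalized solution $u$ with $\vp_u=\vp$. It is convex and satisfies $V_\vp\leq u\leq V_\vp+1$. Let $\Omega=\{u>V_\vp\}$.

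(1) On $\Omega$ the function $u$ is smooth and spacelike, it satisfies \eqref{eq}, and $D^2u$ has rank $d(\vp)$. The set $\Omega$ is nonempty if and only if $d(\vp)\geq k$.

(2) A classical solution with datum $\vp$ exists if and only if $\Omega=\R^n$. In that case it equals $u$, and $Du(\R^n)$ is the relative interior of $\conv(\F_\vp)$.

(3) If $k\leq2$ and $d(\vp)\geq k$, then $\Omega=\R^n$.
\end{theo}

The existence of classical solutions in (3) is known \cite{BSS2,BSe}. Here it is a special case of Lemma \ref{regular}. The next statement needs no assumption on completeness, curvature bounds or the regularity of the datum.

\begin{coro}\label{cor}
(1) Every classical solution $u$ is convex and is determined by $\vp_u$. It is strictly convex if $d(\vp_u)=n$. Otherwise $\M_u$ splits off a flat factor of dimension $n-d(\vp_u)$.

(2) If $\M_u$ is entire, spacelike and admissible with $\inf\s_k>0$, then $d(\vp_u)\geq k$.

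(3) Let $d(\vp)\geq k$, and for $\la>0$ let $u^\la$ be the generalized solution of $\s_k=\binom nk\la^{-k}$ with datum $\vp$. Then each point of $\D_\vp$ lies on exactly one of the graphs $\M_{u^\la}$.
\end{coro}

For $k=2$, admissibility follows from $\s_2>0$ after a time reflection. So (1) settles the convexity question of \cite{BSe}, and (1) and (3) remove the continuity hypothesis from the uniqueness and foliation theorems there. By (2), a wedge is never the domain of dependence of an entire hypersurface with scalar curvature below a negative constant. This was known for $n\leq3$ \cite{BSS2,BSe}.

It remains to decide when $\Omega=\R^n$ for $k\geq3$. We call $\F$ a $C^1$ (or $C^{1,1}$) \emph{manifold with corners} if every $\xi\in\F$ has a chart of the following kind. There are integers $m=m(\xi)\geq0$ and $c=c(\xi)\geq0$, and a $C^1$ (or $C^{1,1}$) embedding $\Psi$ of a ball about $0\in\R^{m+c}$ into $\dS$, with $\Psi(0)=\xi$, that maps the part of the ball in $\R^m\times[0,\infty)^c$ onto a neighborhood of $\xi$ in $\F$. Thus $m(\xi)$ is the dimension of the stratum through $\xi$. The regularity of $q$ is read in these charts.

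\begin{theo}\label{thm2}
Let $\F\subset\dS$ be a closed set that is a manifold with corners, and assume that its affine hull has dimension at least $k$.

(1) If $\F$ and $q$ are $C^{1,1}$, then \eqref{eq}--\eqref{asym} has a classical solution if and only if
\be\label{strata}
m(\xi)\geq \frac k2-1\quad\text{for all }\xi\in\F.
\ee

(2) If $\F$ and $q$ are $C^1$, if \eqref{strata} holds, and if $m(\xi)+c(\xi)\geq k-1$ for all $\xi\in\F$, then \eqref{eq}--\eqref{asym} has a classical solution.

In particular, if $\F$ is the closure of an open set with $C^1$ boundary, then for every $q\in C^1(\F)$ there is a unique classical solution. It is smooth and strictly convex, and its Gauss map image is the interior of $\conv(\F)$.
\end{theo}

The last assertion contains the main theorem of \cite{WX2}. It lowers $\partial\F\in C^{1,1}$ and $q\in C^{2,1}$ to $C^1$, and it imposes no condition on $q$ along $\partial\F$. For $k\geq3$, neither $C^1$ hypothesis can be weakened to Lipschitz. For $\partial\F$ this follows from (1): a spherical simplex with $q=0$ admits no classical solution. For $q$ we have a sharp threshold.

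\begin{theo}\label{thm3}
Let $k\geq3$. There is a constant $a_*=a_*(n,k)\in[1,\infty)$ with the following properties.

(1) If $\F=\dS$ and $|q(\theta)-q(\eta)|\leq L|\theta-\eta|$ for some $L<a_*$, then \eqref{eq}--\eqref{asym} has a classical solution.

(2) For every closed set $\F$, every $\xi\in\F$ and every $a\geq a_*$, problem \eqref{eq}--\eqref{asym} with $q(\theta)=-a|\theta-\xi|$ has no classical solution.
\end{theo}

Consequently, all continuous perturbations on a closed set $\F$ can be prescribed if and only if $k\leq2$ and the affine hull of $\F$ has dimension at least $k$. We do not compute $a_*$. For a completely general datum and $k\geq3$, we have no criterion for smoothness more explicit than Theorem \ref{thm1}(2).

\subsection{Ideas of the proof and relation to earlier work}
The method of \cite{WX1,WX2} needs barriers and a spacelike cutoff function with precise behavior at infinity. This is where the hypotheses on $\F$ and $q$ enter. We instead approximate $\vp$ from below by smooth data, and we use arguments that are invariant under the Lorentz group.

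Uniqueness comes from maximizing the Lorentzian distance between two hypersurfaces, an idea used for $k=1$ in \cite{BSS2}. We apply isometries to make the supremum attained, and then use the Crandall--Ishii lemma. No completeness or curvature bound is needed.

Regularity comes from a Pogorelov type estimate whose cutoff is the support function with respect to a point of $\D_\vp$. The constant depends only on $n$ and $k$. The third order terms are handled by a concavity inequality of Zhang \cite{Zh}, which builds on Guan--Ren--Wang \cite{GRW}. See \cite{LT} for a related Euclidean estimate, and \cite{Sm} for singular sets of convex hypersurfaces in hyperbolic space.

The number $k/2$ is the analogue of Caffarelli's bound \cite{Caf} for the Monge--Amp\`ere equation, and Lemma \ref{simplex} adapts the volume estimate behind that bound. For $k=n$ the same threshold appears in the cocompact theory of \cite{BF}; see also \cite{Nie} on slopes at flat boundary pieces. Our singular barriers are Lorentzian versions of the examples of Pogorelov \cite{Pog}, Caffarelli \cite{Caf} and Urbas \cite{Urb}.

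\subsection{Outline}
Section \ref{seccomp} proves the comparison principle and Section \ref{secest} the local estimates. Section \ref{secconv} constructs the solution. Section \ref{secleg} studies its Legendre transform and completes the proofs of Theorem \ref{thm1} and Corollary \ref{cor}. Section \ref{secbar} constructs the singular barriers. Section \ref{secblow} treats $C^1$ and Lipschitz data by a blow-up argument.

\section{Generalized solutions and the comparison principle}\label{seccomp}

Put $N=\binom nk$. If $\psi\in C^2$ and $|D\psi|<1$, the principal curvatures of $\M_\psi$ are the eigenvalues of
\[a[\psi]=\frac1w\,\gamma\,D^2\psi\,\gamma,\qquad w=\sqrt{1-|D\psi|^2},\quad \gamma=(I-D\psi\otimes D\psi)^{-1/2}.\]
Let $\Theta$ be the set of symmetric matrices with eigenvalues in $\Gamma_k$ and $\s_k\geq N$. Let $\Theta^\circ$ be the subset where $\s_k>N$. Then $\Theta$ is closed, $\Theta^\circ$ is open, and every matrix in $\Theta$ has at least $k$ positive eigenvalues. By ellipticity,
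\be\label{ell}
A\in\Theta,\quad P\geq0,\quad P\neq0\quad\Longrightarrow\quad A+P\in\Theta^\circ.
\ee

Let $u:\R^n\to\R$ be $1$-Lipschitz. We call $u$ a \emph{subsolution} if $a[\psi](x)\in\Theta$ whenever $\psi\in C^2$, $|D\psi(x)|<1$, and $u-\psi$ has a local maximum at $x$. We call $u$ a \emph{supersolution} if $a[\psi](x)\notin\Theta^\circ$ whenever $\psi\in C^2$, $|D\psi(x)|<1$, and $u-\psi$ has a local minimum at $x$. A \emph{generalized solution} is both. By \eqref{ell}, classical solutions are generalized solutions.

As usual \cite{CIL}, sub- and supersolutions are preserved by locally uniform limits. They are also preserved by isometries of $\R^{n,1}$ that respect the time orientation. Indeed, these isometries map entire $1$-Lipschitz graphs to such graphs, and they preserve one-sided contact and principal curvatures.

The function $r-u(r\theta)$ is nondecreasing in $r$, and $u(r\theta)\leq u(x)+r-x\cdot\theta+o(1)$ for each fixed $x$. Hence
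\be\label{phiu}
\vp_u(\theta)=\sup_{x\in\R^n}\big(x\cdot\theta-u(x)\big).
\ee
In particular $\vp_u$ is lower semicontinuous. For $p=(p',p_{n+1})\in\R^{n,1}$ write $\ell_p(\xi)=p'\cdot\xi-p_{n+1}$. Then $p\in\D_\vp$ if and only if $\ell_p<\vp$ on $\dS$.

\begin{lemm}\label{hyp}
If $u$ is a subsolution and $\ell_p\leq\vp_u$ on $\dS$, then
\[u(x)\leq p_{n+1}+\sqrt{1+|x-p'|^2}\quad\text{for all }x\in\R^n.\]
Consequently $\vp=\vp_u$ is a datum, and $V_\vp\leq u\leq V_\vp+1$.
\end{lemm}
\begin{proof}
After a translation, $p=0$. Let $\psi=\sqrt{R^2+|x|^2}$ with $R>1$. The continuous functions $\theta\mapsto u(r\theta)-r$ decrease to $-\vp_u\leq0$ as $r\to\infty$. By compactness of $\dS$, we get $\limsup_{|x|\to\infty}(u-\psi)\leq0$. If $u>\psi$ somewhere, then $u-\psi$ attains its maximum. This is impossible because $a[\psi]=I/R\notin\Theta$. Now let $R\downarrow1$.

If $\vp_u\equiv+\infty$, the bound would hold for every $p$, which is absurd. Finally, $u\geq V_\vp$ by \eqref{phiu}, and the choice $p=(x,V_\vp(x))$ gives $u(x)\leq V_\vp(x)+1$.
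\end{proof}

It follows that the set of lightlike directions of a solution is the closure of $\F_{\vp_u}$. Together with Dini's theorem, this justifies our reformulation of \eqref{asym}.

\begin{prop}\label{comp}
Let $\lu$ be a subsolution and $\uu$ a supersolution. If $\vp_{\lu}\geq\vp_{\uu}$ on $\dS$, then $\lu\leq\uu$ on $\R^n$.
\end{prop}
\begin{proof}
Suppose not. Let $\delta>0$ be the supremum of the Lorentzian distances between points $X\in\M_{\uu}$ and points $Y\in\M_{\lu}$ in the timelike future of $X$. By \eqref{phiu}, each $X\in\M_{\uu}$ satisfies $\ell_X\leq\vp_{\uu}\leq\vp_{\lu}$. So Lemma \ref{hyp} gives $\delta\leq1$. By the definition of $\delta$,
\be\label{dist}
\lu(y)-\uu(x)\leq\sqrt{\delta^2+|x-y|^2}\quad\text{for all }x,y\in\R^n.
\ee

\textbf{Step 1.} We make the supremum attained. Choose pairs $X_i,Y_i$ at distance $\delta_i\to\delta$. Apply to both graphs an isometry that sends $X_i$ to $0$ and $Y_i$ to $(0,\delta_i)$. We obtain $1$-Lipschitz subsolutions $\lu_i$ and supersolutions $\uu_i$ that satisfy \eqref{dist}, with $\lu_i(0)=\delta_i$ and $\uu_i(0)=0$. Pass to a locally uniform limit along a subsequence. We may therefore assume that \eqref{dist} is an equality at $x=y=0$. The data at infinity play no further role.

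\textbf{Step 2.} At the origin, $\sqrt{\delta^2+|z|^2}$ has gradient $0$ and Hessian $I/\delta$. By the Crandall--Ishii lemma \cite[Theorem 3.2]{CIL}, there are symmetric matrices $A,B$ such that $(0,A)$ lies in the closed superjet of $\lu$ at $0$, $(0,B)$ lies in the closed subjet of $\uu$ at $0$, and
\[A\eta\cdot\eta-B\zeta\cdot\zeta\leq\frac2\delta|\eta-\zeta|^2\quad\text{for all }\eta,\zeta\in\R^n.\]
Since $a[\psi]=D^2\psi$ where $D\psi=0$, we have $A\in\Theta$ and $B\notin\Theta^\circ$. Taking $\eta=\zeta+tA\zeta$ with $t>0$ small gives
\[B\geq A+2tA^2+t^2A^3-\frac{2t^2}\delta A^2\geq A+tA^2.\]
Since $A\neq0$, \eqref{ell} yields $B\in\Theta^\circ$, a contradiction.
\end{proof}

\section{Local estimates}\label{secest}

We use the following existence theorem. It is \cite[Theorem 3]{WX1}; the case $k=1$ is due to \cite{Tre,CT} and the case $k=n$ to \cite{Li}.

\medskip
\noindent\emph{For every $\vp\in C^\infty(\dS)$ there is a smooth entire spacelike solution $u$ of \eqref{eq}, with positive principal curvatures, such that $u(x)-|x|+\vp(x/|x|)\to0$ as $|x|\to\infty$.}
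\medskip

By convexity, $|Du(x)|\to1$ as $|x|\to\infty$ for such a solution. So $Du$ is a diffeomorphism onto the open unit ball $B_1$.

We write $\s_k^{pp}=\s_{k-1}(\ka|p)$ and, for $p\neq q$, $\s_k^{pp,qq}=\s_{k-2}(\ka|pq)$. Here the entries listed after the bar are omitted. The next lemma is a form of Zhang's inequality \cite{Zh}; see also \cite[Section 3]{LT}. We include a short proof.

\begin{lemm}\label{concave}
Let $k\geq2$. There is $C_0=C_0(n,k)$ with the following property. If $\ka_1\geq\cdots\geq\ka_n>0$, $\s_k(\ka)=N$, $\ka_1\geq C_0$ and $\sum_p\s_k^{pp}z_p=0$, then
\[-\sum_{p\neq q}\s_k^{pp,qq}z_pz_q+\frac2{\ka_1}\sum_{p>1}\s_k^{pp}z_p^2\geq\Big(1+\frac1k\Big)\frac{\s_k^{11}z_1^2}{\ka_1}.\]
\end{lemm}
\begin{proof}
Write $\s_k=S(\ka_1+g)$, where $S=\s_k^{11}=\s_{k-1}(\ka|1)$ and $g=\s_k(\ka|1)/S\geq0$. The functions $S^{1/(k-1)}$ and $g$ are concave on the positive cone. Let dots denote derivatives along $\ka+tz$ at $t=0$. Since $\dot\s_k=0$, we have $\dot S/S=-(z_1+\dot g)/(\ka_1+g)$. Differentiating $\log\s_k=\log S+\log(\ka_1+g)$ twice gives
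\be\label{conc1}
-\ddot\s_k\geq\s_k\left[\frac1{k-1}\Big(\frac{\dot S}S\Big)^2+\Big(\frac{z_1+\dot g}{\ka_1+g}\Big)^2\right]=\frac k{k-1}\,\frac{S(z_1+\dot g)^2}{\ka_1+g}.
\ee

Put $\e=\ka_k/\ka_1\leq N^{1/k}/\ka_1$, and $S_p=\s_{k-2}(\ka|1p)$ for $p>1$. Comparing monomials, we find with $C=C(n,k)$ that
\[g\leq C\ka_k,\qquad \s_{k-1}(\ka|1p)\leq C\ka_kS_p,\qquad \ka_kS_p\leq CS,\qquad \ka_1S_p\leq\s_k^{pp}.\]
Hence $g_p:=\partial g/\partial\ka_p=(\s_{k-1}(\ka|1p)-gS_p)/S$ satisfies $Sg_p^2\leq C\ka_kS_p\leq C\e\s_k^{pp}$. Therefore $S\dot g^2\leq C\e\sum_{p>1}\s_k^{pp}z_p^2$. For $0<\eta<1$ we have $(z_1+\dot g)^2\geq(1-\eta)z_1^2-\dot g^2/\eta$, so \eqref{conc1} gives
\[-\ddot\s_k\geq\frac k{k-1}\cdot\frac{1-\eta}{1+C\e}\cdot\frac{Sz_1^2}{\ka_1}-\frac{C\e}{\eta\ka_1}\sum_{p>1}\s_k^{pp}z_p^2.\]
Since $k/(k-1)>1+1/k$, it suffices to fix $\eta$ small and then take $C_0$ large.
\end{proof}

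\begin{prop}\label{pog}
Let $u$ be the solution above with datum $\vp\in C^\infty(\dS)$, and let $\nu$ be its future unit normal. Let $p\in\D_\vp$ and $v=-\langle X-p,\nu\rangle$. Then $v\leq1$ on $\M_u$, and the largest principal curvature $\ka_1$ satisfies
\[\ka_1v^{2n}\leq C_1(n,k)\quad\text{on }\{v>0\}.\]
\end{prop}
\begin{proof}
Let $u^*(\xi)=\sup_x(x\cdot\xi-u(x))$. It is lower semicontinuous, and it equals $\vp$ on $\dS$ by \eqref{phiu}. At a point where $Du=\xi$ we have
\[v=\frac{\ell_p(\xi)-u^*(\xi)}{\sqrt{1-|\xi|^2}}.\]
Lemma \ref{hyp} gives $u^*\geq\ell_p-\sqrt{1-|\xi|^2}$, so $v\leq1$. Since $\ell_p<\vp$ on $\dS$, the set $\{u^*\leq\ell_p\}$ is a compact subset of $B_1$. Hence $\{v\geq0\}$ is compact in $\M_u$.

If $k=1$, then $\ka_1\leq n$ and we are done. Let $k\geq2$, and suppose that $\{v>0\}$ is nonempty. Let $X_0$ be a maximum point of $\ka_1v^{2n}$ on this set. We may assume that $\ka_1(X_0)\geq C_0$. The smooth function $\psi=\ka_1(X_0)(v(X_0)/v)^{2n}$ touches $\ka_1$ from above at $X_0$.

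Choose an orthonormal frame in which the second fundamental form $h_{ij}$ is diagonal at $X_0$, with $\ka_1=\cdots=\ka_\mu>\ka_{\mu+1}\geq\cdots\geq\ka_n$. Put $L=\s_k^{ij}\nabla_i\nabla_j$ and $Q=\sum_i\s_k^{ii}\ka_i^2$. We use $X_{ij}=h_{ij}\nu$, the Weingarten, Codazzi and Gauss equations, and the derivatives of \eqref{eq}. They give $\sum_p\s_k^{pp}h_{pp1}=0$ and
\begin{align}
Lv&=Qv-kN,\label{Lv}\\
\sum_i\s_k^{ii}h_{11ii}&=\sum_{p\neq q}\s_k^{pp,qq}\big(h_{pq1}^2-h_{pp1}h_{qq1}\big)+\ka_1Q-kN\ka_1^2.\label{simons}
\end{align}
By \cite[Lemma 5]{BCD}, at $X_0$ we have
\be\label{bcd}
h_{pqi}=\psi_i\delta_{pq}\quad(p,q\leq\mu),\qquad \psi_{ii}\geq h_{11ii}+2\sum_{l>\mu}\frac{h_{1li}^2}{\ka_1-\ka_l}.
\ee
For $l>\mu$ we have $\s_k^{11,ll}+\s_k^{11}/(\ka_1-\ka_l)=\s_k^{ll}/(\ka_1-\ka_l)\geq\s_k^{ll}/\ka_1$. Keep the terms $i=1$ and $i=l$ of the last sum in \eqref{bcd}, and the terms $h_{1l1}^2$ in \eqref{simons}. We obtain
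\[L\psi\geq-\sum_{p\neq q}\s_k^{pp,qq}h_{pp1}h_{qq1}+\frac2{\ka_1}\sum_{l>\mu}\s_k^{ll}\big(h_{ll1}^2+\psi_l^2\big)+\ka_1Q-kN\ka_1^2.\]

If $\mu=1$, we apply Lemma \ref{concave} with $z_p=h_{pp1}$. If $\mu>1$, then \eqref{bcd} and the symmetry of $h_{ijl}$ give $\psi_i=0$ for all $i\leq\mu$. In that case we only use that the first term on the right is nonnegative, by the concavity of $\s_k^{1/k}$. In both cases
\[L\log\psi\geq\frac1k\sum_i\s_k^{ii}(\log\psi)_i^2+Q-kN\ka_1.\]
On the other hand, \eqref{Lv} gives
\[L\log\psi=\frac1{2n}\sum_i\s_k^{ii}(\log\psi)_i^2-2nQ+\frac{2nkN}v.\]
Thus $(2n+1)Q-kN\ka_1\leq2nkN/v$. Since $Q\geq\s_k^{11}\ka_1^2\geq\frac knN\ka_1$, we get $\ka_1v\leq2n$ at $X_0$. As $v\leq1$, the proposition follows.
\end{proof}

This estimate controls the gradient as well as the Hessian.

\begin{lemm}\label{ball}
In the setting of Proposition \ref{pog}, let $A(x)=u(x)-p_{n+1}-(x-p')\cdot Du(x)$. Suppose that $A(x_0)\geq2\delta>0$ and $|x_0-p'|\leq R$. Then there is $\rho=\rho(n,k,\delta,R)>0$ such that
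\be\label{C11}
1-|Du|^2\geq\delta^2\quad\text{and}\quad 0\leq D^2u\leq C_1\delta^{-2n}I\quad\text{in }B_\rho(x_0).
\ee
\end{lemm}
\begin{proof}
We have $A=wv$ with $w=\sqrt{1-|Du|^2}\leq1$ and $v\leq1$. So $w\geq\delta$ and $v\geq\delta$ wherever $A\geq\delta$. Since $D^2u\leq\ka_1I$, the inequalities \eqref{C11} hold at all such points. There we also have $|DA|=|D^2u\,(x-p')|\leq C_1\delta^{-2n}|x-p'|$. Integrating along rays from $x_0$ shows that $A\geq\delta$ in $B_\rho(x_0)$, where $\rho=\min\{1,\delta^{2n+1}/(C_1(R+1))\}$.
\end{proof}

\section{Construction and regularity of the solution}\label{secconv}

Fix a datum $\vp$. Write $V=V_\vp$, and let $E$ be the linear space parallel to the affine hull of $\F_\vp$. Choose smooth functions $\vp_j$ on $\dS$ that increase pointwise to $\vp$. Let $u_j$ be the corresponding solutions from Section \ref{secest}.

By Proposition \ref{comp} the sequence $u_j$ is decreasing, and $u_j\geq V_{\vp_j}\geq V$. Hence it converges locally uniformly to a convex generalized solution $u$. By \eqref{phiu}, $\vp_u=\sup_j\vp_j=\vp$. Uniqueness follows from Proposition \ref{comp}, and $V\leq u\leq V+1$ follows from Lemma \ref{hyp}.

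We call $\theta\in\F_\vp$ a \emph{singular direction} if $u(x)=x\cdot\theta-\vp(\theta)$ for some $x\in\R^n$. Such an equality holds for some $\theta$ exactly when $x\notin\Omega$. Since $u\geq V$ and $u$ is $1$-Lipschitz, it implies
\be\label{ray}
u(x+s\theta)=u(x)+s\quad\text{for all }s\geq0.
\ee
So $\Omega=\R^n$ if and only if there is no singular direction.

\begin{lemm}\label{smooth}
On $\Omega$, the function $u$ is a smooth spacelike solution of \eqref{eq}, and $\ker D^2u=E^\perp$.
\end{lemm}
\begin{proof}
\textbf{Step 1.} We prove smoothness. Let $x_0\in\Omega$, and choose $\delta>0$ such that $p=(x_0,u(x_0)-3\delta)\in\D_\vp$. By compactness of $\dS$, $p\in\D_{\vp_j}$ for large $j$. Let $A_j$ be the function of Lemma \ref{ball} for $u_j$ and $p$. Then $A_j(x_0)\geq3\delta$, so the $u_j$ satisfy \eqref{C11} in a fixed ball about $x_0$. There the curvatures $\ka[\M_{u_j}]$ stay in a compact subset of $\Gamma_k$. The equation $\s_k^{1/k}(a[u_j])=N^{1/k}$ is therefore uniformly elliptic and concave. By the Evans--Krylov and Schauder estimates, $u_j\to u$ smoothly near $x_0$.

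\textbf{Step 2.} Let $\xi=Du(x_0)$, and consider the closed convex set
\[K=\{x\in\R^n: u(x)=u(x_0)+\xi\cdot(x-x_0)\}.\]
We claim that $K\subset\Omega$. If $x\in K\cap\Omega$, then $Du(x)=\xi$, and $A_j(x)\to3\delta$ by Step 1. By Lemma \ref{ball}, the Lipschitz constant of $u$ in $B_\rho(x)$ is less than $1$, where $\rho$ is uniform for $x$ in bounded sets. By \eqref{ray}, $B_\rho(x)\subset\Omega$. Thus $K\cap\Omega$ is open and closed in $K$, which proves the claim.

\textbf{Step 3.} We use the constant rank theorem of Bian--Guan \cite[Theorem 1.1]{BG}. It states that a smooth convex solution of a smooth elliptic equation $G(D^2u,Du)=0$ has a Hessian of locally constant rank, provided $M\mapsto G(M^{-1},\xi)$ is convex on positive definite matrices for each $\xi$. This condition holds here. Indeed, $M\mapsto\s_k(M^{-1})$ is a symmetric convex function of the eigenvalues of $M$, and it is composed with a linear map of $M$.

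It follows that the level set $K=\{x\in\Omega:Du(x)=\xi\}$ is a submanifold without boundary, with tangent space $\ker D^2u$. Being closed and convex, it is the affine space $x_0+\ker D^2u(x_0)$.

Let $e\in\ker D^2u(x_0)$ and $\theta\in\F_\vp$. Then $u(x_0)+t\,\xi\cdot e\geq(x_0+te)\cdot\theta-\vp(\theta)$ for all $t\in\R$, so $\theta\cdot e=\xi\cdot e$. Hence $e\in E^\perp$. Conversely, if $e\in E^\perp$, then $V$ is affine along each line with direction $e$. The same holds for $u$, because $u$ is convex and $u-V$ is bounded.
\end{proof}

\section{The Legendre transform and regular directions}\label{secleg}

We keep the notation of Section \ref{secconv}. The Legendre transform $u^*$ is convex and lower semicontinuous, and $u^*=\vp$ on $\dS$. Since $u\leq V+1$,
\be\label{domain}
\conv(\F_\vp)\subset\dom u^*\subset\overline{\conv(\F_\vp)}.
\ee
A direction $\theta\in\F_\vp$ is singular exactly when $u^*$ has a subgradient at $\theta$. In this section $w=\sqrt{1-|\xi|^2}$, and $|\cdot|$ also denotes $k$-dimensional volume.

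\begin{lemm}\label{simplex}
Let $\Delta\subset\bar B_1$ be a $k$-dimensional simplex, and let $\tau$ be a unit vector parallel to it. Suppose that $0\leq u^*-\ell\leq h$ on $\Delta$, where $\ell$ is affine and $h>0$. Then, with $c=c(n,k)>0$,
\[h^k\geq c\,|\Delta|^2\inf_{\xi\in\Delta\cap B_1}\frac{w^2+(\xi\cdot\tau)^2}{w^{k+2}}\geq c\,|\Delta|^2.\]
\end{lemm}
\begin{proof}
The functions $u_j^*$ are smooth in $B_1$ and lower semicontinuous, and they increase to $u^*$. By compactness, $|u_j^*-\ell|\leq h$ on $\Delta$ for some large $j$. The principal radii $1/\ka_i$ of $\M_{u_j}$ are the eigenvalues of $D^2u_j^*$ with respect to the quadratic form
\[G(\eta)=\frac1w\Big(|\eta|^2+\frac{(\xi\cdot\eta)^2}{w^2}\Big).\]
Let $P$ be the linear $k$-plane parallel to $\Delta$. Any $k$ of the principal curvatures have product at most $N$. So the interlacing of eigenvalues gives
\be\label{detP}
\det\big(D^2u_j^*|_P\big)\geq\frac1N\det(G|_P)\geq\frac{w^2+(\xi\cdot\tau)^2}{Nw^{k+2}}.
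\ee

Take a closed ellipsoid $\mathcal E$ in the relative interior of $\Delta$ with $|\mathcal E|\geq c|\Delta|$. Let $\pi\geq0$ be the quadratic polynomial on the plane of $\Delta$ that vanishes at the center of $\mathcal E$ and equals $3h$ on $\partial\mathcal E$. Then $u_j^*-\ell-\pi$ attains its maximum over $\mathcal E$ at an interior point. At that point
\[\det\big(D^2u_j^*|_P\big)\leq\det D^2\pi=C_kh^k|\mathcal E|^{-2}.\]
Together with \eqref{detP}, this proves the lemma.
\end{proof}

\begin{lemm}\label{regular}
Let $d(\vp)\geq k$ and $\xi_0\in\F_\vp$. Suppose that, for some integer $m\geq\max\{0,k/2-1\}$, there are linearly independent vectors $\tau_1,\dots,\tau_m$, numbers $b_i$, and curves $c_i:(-s_0,s_0)\to\F_\vp$ such that
\[c_i(s)=\xi_0+s\tau_i+O(s^2),\qquad \vp(c_i(s))\leq\vp(\xi_0)+b_is+O(s^2).\]
Then $\xi_0$ is not a singular direction.
\end{lemm}
\begin{proof}
After discarding some curves, we may assume that $m\leq k-1$. Suppose that $\xi_0$ is singular.

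\textbf{Step 1.} We choose a good subgradient. For $\eta\in E$ let
\[g(\eta)=\lim_{t\downarrow0}\frac{u^*(\xi_0+t\eta)-u^*(\xi_0)}t.\]
Since $u^*$ has a subgradient at $\xi_0$, we have $g>-\infty$. The function $g$ is convex and positively homogeneous of degree one. It is finite on the cone generated by $\dom u^*-\xi_0$, which has nonempty interior in $E$. By Alexandrov's theorem, $g$ has a second order Taylor expansion at some interior point $\eta_0$ of this cone. Note that $\eta_0\cdot\xi_0<0$. With $x=Dg(\eta_0)$, convexity and homogeneity give
\[g(\eta)\geq x\cdot\eta\ \text{ on }E,\qquad g(\eta)\leq x\cdot\eta+K|\eta-\eta_0|^2\ \text{ near }\eta_0.\]
Since $u^*(\xi_0+\eta)-u^*(\xi_0)\geq g(\eta)$, the function
\[f(\xi)=u^*(\xi)-u^*(\xi_0)-x\cdot(\xi-\xi_0)\]
is nonnegative. We have $f(c_i(s))\leq b_i's+O(s^2)$ for both signs of $s$, so $b_i'=0$. After enlarging $K$, we get $f(c_i(s))\leq Ks^2$ for small $s$.

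\textbf{Step 2.} The vectors $\tau_1,\dots,\tau_m$ lie in $E\cap\xi_0^\perp$, so $\eta_0$ is independent of them. Choose unit vectors $\tau_{m+1},\dots,\tau_{k-1}\in E$ such that $\eta_0,\tau_1,\dots,\tau_{k-1}$ are independent. For small $\e,t>0$, let $\Delta$ be the simplex with vertices
\[\xi_0,\qquad \xi_0+t\eta_0,\qquad c_i(\e\sqrt t)\ \ (1\leq i\leq m),\qquad \xi_0+t(\eta_0+\e\tau_i)\ \ (m<i<k).\]
Fix $\e$, and take $t$ small depending on $\e$. By Step 1, $f\leq2K\e^2t$ at the vertices, and hence on $\Delta$. With constants independent of $\e$ and $t$, we have
\[|\Delta|\geq c\,t\,(\e\sqrt t)^m(\e t)^{k-1-m}=c\,\e^{k-1}t^{k-m/2}.\]
Moreover, $w^2\leq2(1-\xi\cdot\xi_0)\leq Ct$ and $|\xi\cdot\eta_0|\geq c$ on $\Delta$. Lemma \ref{simplex} with $\tau=\eta_0/|\eta_0|$ gives
\[(2K\e^2t)^k\geq c\,\e^{2k-2}\,t^{2k-m-(k+2)/2}\geq c\,\e^{2k-2}t^k.\]
The last step uses $m\geq k/2-1$. For small $\e$ this is a contradiction.
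\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Existence, uniqueness, convexity and the first sentence of (1) were proved in Section \ref{secconv}. If $\Omega\neq\emptyset$, then $\s_k>0$ forces $d(\vp)=\operatorname{rank}D^2u\geq k$.

Conversely, let $d(\vp)\geq k$. Take a point $\xi$ in the relative interior of $\dom u^*$ at which $u^*|_{\xi+E}$ has a second order Taylor expansion. Let $x$ be a subgradient at $\xi$. Then $f(\eta)=u^*(\eta)-x\cdot\eta+u(x)$ is nonnegative, and $f(\eta)\leq K|\eta-\xi|^2$ for $\eta\in\xi+E$ near $\xi$. If $x\notin\Omega$, then $f(\theta)=0$ for some $\theta\in\F_\vp$. Choose unit vectors $\tau_1,\dots,\tau_{k-1}\in E$ that, together with $\theta-\xi$, are independent. Lemma \ref{simplex} for the simplex with vertices $\xi$, $\theta$, $\xi+\e\tau_i$ gives $(K\e^2)^k\geq c\,\e^{2k-2}$. This is false for small $\e$. So $x\in\Omega$, and (1) is proved.

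A classical solution with datum $\vp$ equals $u$ by uniqueness, and then \eqref{ray} shows that $\Omega=\R^n$. The converse follows from (1). In this case $Du(\R^n)$ contains the relative interior of $\dom u^*$ and is contained in $\dom u^*$. It is open in the affine hull of $\F_\vp$, because $D^2u$ has rank $d(\vp)$. Now \eqref{domain} gives (2). Part (3) is Lemma \ref{regular} with $m=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows from Lemma \ref{hyp}, Theorem \ref{thm1} and Lemma \ref{smooth}.

For (2), rescale so that $u$ is a subsolution, and let $\vp=\vp_u$. If $d(\vp)<k$, the generalized solution with datum $\vp$ is $V_\vp$. Proposition \ref{comp} then gives $u=V_\vp$, which is not spacelike.

For (3), note that $u^\la(\la x)/\la$ is the generalized solution of \eqref{eq} with datum $\vp/\la$. By Proposition \ref{comp}, $u^\la$ is nondecreasing in $\la$. By Lemma \ref{hyp},
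\[V_\vp(y)\leq u^\la(y)\leq V_\vp(x)+\sqrt{\la^2+|x-y|^2}\quad\text{for all }x,y.\]
So $u^\la\to V_\vp$ as $\la\to0$. These bounds also show that any limit of $u^{\la_i}$ with $\la_i\to\la>0$ has datum $\vp$. By uniqueness, $u^\la$ is continuous in $\la$.

Fix a $k$-simplex with vertices in $\F_\vp$, and let $M$ be the maximum of $\vp$ at its vertices. On this simplex $-u^\la(0)\leq(u^\la)^*\leq M$. After rescaling, Lemma \ref{simplex} gives $u^\la(0)+M\geq c\la$. So $u^\la\to\infty$ as $\la\to\infty$, and the graphs cover $\D_\vp$. Finally, suppose that $\la<\mu$ and $u^\la(x)=u^\mu(x)>V_\vp(x)$. Both functions are smooth near $x$, and $u^\mu$ touches $u^\la$ from above. This gives $\mu^{-k}\geq\la^{-k}$, a contradiction.
\end{proof}

\section{Construction of singular barriers}\label{secbar}

In this section $l$ is an integer with $1\leq l<k/2$. We write $x=(y,z)\in\R^{n-l}\times\R^l$ and $\theta=(\theta_y,\theta_z)$. The basis vector $e_n$ lies in the second factor.

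\begin{lemm}\label{barrier}
There are a constant $a=a(n,k,l)>0$ and a supersolution $\uu$ such that $\uu(0)=0$ and $\vp_{\uu}(\theta)\leq a|\theta_y|$ on $\dS$.
\end{lemm}
\begin{proof}
Let $\beta=2(k-l)/(k-2l)>2$. For $r\geq0$ define
\[P(r)=\frac{r^{\beta-1}}{1+r^{\beta-2}},\qquad f(r)=\int_0^r\frac{P}{\sqrt{1+P^2}}\,ds,\]
and let $W(y,z)=\sqrt{f(|y|)^2+|z|^2}$. This function is $1$-Lipschitz. Where $r=|y|>0$ it is smooth and spacelike, with principal curvatures
\[P'\ \ (\text{once}),\qquad \frac Pr\ \ (n-l-1\text{ times}),\qquad \frac{\sqrt{1+P^2}}f\ \ (l\text{ times}).\]
For $r\geq1$ these are all bounded. For $r\leq1$, the first $n-l$ of them are $O(r^{\beta-2})$ and the last $l$ are $O(r^{-\beta})$. Hence, for $r\leq1$,
\[\s_k\leq Cr^{-\beta l+(\beta-2)(k-l)}=C.\]
So for large $\Lambda$, the function $\uu(x)=\Lambda W(x/\Lambda)$ satisfies $\s_k\leq N$ wherever $y\neq0$.

It remains to test $\uu$ on $\{y=0\}$, where $\uu=|z|$. If $z\neq0$, no function with gradient of length less than $1$ touches $\uu$ from below at $(0,z)$. If $\psi$ touches $\uu$ from below at the origin, then $D^2\psi(0)\leq0$ on $\R^{n-l}$, because $f(r)=o(r^2)$. Thus $a[\psi](0)$ has at most $l<k$ positive eigenvalues. This shows that $\uu$ is a supersolution.

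Finally, $a_0=\int_0^\infty(1-f')\,dr$ is finite, and $f(r)\geq r-a_0$. For $\theta\in\dS$, the Cauchy--Schwarz inequality gives
\[W(x)\geq|\theta_y|f(|y|)+z\cdot\theta_z\geq x\cdot\theta-a_0|\theta_y|.\]
By \eqref{phiu}, we may take $a=\Lambda a_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(1)]
Let $\vp=-q$ on $\F$ and $\vp=+\infty$ elsewhere, and let $u$ be the generalized solution. Suppose that \eqref{strata} holds. At each point of $\F$, Lemma \ref{regular} applies to the images under $\Psi$ of the coordinate axes of $\R^m$. So there is no singular direction, and $u$ is classical.

Now suppose that $m=m(\xi)<k/2-1$ for some $\xi\in\F$, and put $l=m+1$. Rotate so that $\xi=e_n$ and $D\Psi(0)(\R^m)=\R^l\cap e_n^\perp$. For $\theta=\Psi(s,t)$, with $s\in\R^m$ and $t\in[0,\infty)^c$, we then have
\[\theta_y=Tt+O(|\theta-e_n|^2),\]
where $T:\R^c\to\R^{n-l}$ is linear and injective. Choose $e\in\R^{n-l}$ with $e\cdot Tt=\sum_it_i$. For $\theta\in\F$ near $e_n$ we get
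\[|\theta_y|\leq Ce\cdot\theta_y+C|\theta-e_n|^2.\]
Since $q$ is $C^{1,1}$, we also have $\vp(\theta)\geq\vp(e_n)+b_0\cdot(\theta-e_n)-C|\theta-e_n|^2$ there, for some $b_0\in\R^n$. With $a$ as in Lemma \ref{barrier}, it follows that
\[\vp(\theta)\geq\vp(e_n)+b_0\cdot(\theta-e_n)+a|\theta_y|-aCe\cdot\theta_y-K|\theta-e_n|^2\]
near $e_n$. As $\vp$ is bounded below, this holds on all of $\dS$ once $K$ is large. On the sphere, $|\theta-e_n|^2=-2e_n\cdot(\theta-e_n)$. So there is $b\in\R^n$ with
\[\vp(\theta)\geq\vp(e_n)+b\cdot(\theta-e_n)+a|\theta_y|\quad\text{on }\dS.\]
Proposition \ref{comp} gives $u(x)\leq\uu(x-b)+b\cdot e_n-\vp(e_n)$. Taking $x=b$ shows that $e_n$ is singular. By Theorem \ref{thm1}(2), there is no classical solution.
\end{proof}

\section{Blow-up at a singular direction}\label{secblow}

Suppose that a generalized solution $u$ has a singular direction. After a rotation and a translation of $\R^{n,1}$, this direction is $e_n$, and $u(0)=0=\vp_u(e_n)$. The translation changes the datum by an affine function.

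Write $x=(x',x_n)$, and use the null coordinates $x^\pm=x_{n+1}\pm x_n$. For $y\in\R^{n-1}$ set
\[\theta(y)=\frac{(2y,\,1-|y|^2)}{1+|y|^2},\qquad \Phi_u(y)=\frac{1+|y|^2}2\,\vp_u(\theta(y)).\]
By \eqref{phiu},
\be\label{Phi}
\Phi_u(y)=\sup_{\M_u}\Big(x'\cdot y-\frac{x^-}2-\frac{|y|^2x^+}2\Big).
\ee
The boost $(x',x^-,x^+)\mapsto(x',x^-/\la,\la x^+)$ maps $\M_u$ to the graph of a generalized solution $u_\la$ with $u_\la(0)=0$. By \eqref{Phi}, $\Phi_{u_\la}(y)=\Phi_u(\la y)/\la$.

Along some sequence $\la_i\downarrow0$, the functions $u_{\la_i}$ converge locally uniformly to a generalized solution $\hat u$ with $\hat u(0)=0$. Using \eqref{Phi} again, we get
\be\label{blow}
0\leq\Phi_{\hat u}(y)\leq\liminf_{i\to\infty}\frac{\Phi_u(\la_iy_i)}{\la_i}\quad\text{whenever }y_i\to y.
\ee
In particular $\vp_{\hat u}(e_n)=0$, so $e_n$ is also a singular direction of $\hat u$.

\begin{proof}[Proof of Theorem \ref{thm2}(2)]
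By Theorem \ref{thm1}(3) we may assume that $k\geq3$. Suppose that there is a singular direction, and normalize as above. Let $\Psi$ be a chart of $\F$ at $e_n$, and let $\mathcal Q=\R^m\times[0,\infty)^c$. Put $Y=\theta^{-1}\circ\Psi$ and $T=DY(0)$. Since $q$ is $C^1$, there is a vector $b$ such that $\Phi_u(Y(z))=b\cdot z+o(|z|)$ for $z\in\mathcal Q$ near $0$. Taking $y_i=Y(\la_iz)/\la_i$ in \eqref{blow} gives
\[0\leq\Phi_{\hat u}(Tz)\leq b\cdot z\quad\text{for all }z\in\mathcal Q.\]
Hence $b\cdot z=0$ for $z\in\R^m$, and $\vp_{\hat u}$ vanishes on the $m$-dimensional submanifold $\theta(T\R^m)$ through $e_n$. Moreover, $\vp_{\hat u}$ is finite on $\theta(T\mathcal Q)$. This set contains an open piece of a round sphere of dimension $m+c$, so $d(\vp_{\hat u})\geq m+c+1\geq k$. By Lemma \ref{regular}, $e_n$ is not singular for $\hat u$, a contradiction.

If $\F$ is the closure of an open set with $C^1$ boundary, then $m\geq n-2\geq k/2-1$, $m+c=n-1$ and $d(\vp)=n$. The last assertion of Theorem \ref{thm2} now follows from Theorem \ref{thm1}.
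\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $a\geq0$, let $U_a$ be the generalized solution with datum $a|\theta'|$, where $\theta=(\theta',\theta_n)$. Then $U_a(0)\geq0$. By Proposition \ref{comp}, $a\mapsto U_a(0)$ is nonincreasing and $1$-Lipschitz, and $U_0(0)=1$. Since $k\geq3$, Lemma \ref{barrier} applies with $l=1$ and shows that $U_a(0)=0$ for large $a$. We define
\[a_*=\min\{a\geq0:U_a(0)=0\}\in[1,\infty).\]

To prove (2), rotate so that $\xi=e_n$. The datum satisfies $\vp(\theta)\geq a_*|\theta'|$ and $\vp(e_n)=0$. Hence the generalized solution satisfies $0\leq u(0)\leq U_{a_*}(0)=0$. So $e_n$ is singular, and there is no classical solution.

To prove (1), suppose that there is a singular direction, and normalize as above. For some $b=(b',b_n)$ we then have $\vp_u(\theta)\leq L|\theta-e_n|+b\cdot(\theta-e_n)$. Therefore $\Phi_u(y)\leq L|y|+b'\cdot y+O(|y|^2)$. By \eqref{blow},
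\[\vp_{\hat u}(\theta)\leq L|\theta'|+b'\cdot\theta'\]
for $\theta\neq-e_n$. The same holds at $-e_n$ by lower semicontinuity. With $B=(b',0)$, Proposition \ref{comp} gives $U_L(x-B)\leq\hat u(x)$, and so $U_L(-B)\leq0$. The function $U_L$ is convex, and it is even by uniqueness. Thus $U_L(0)\leq U_L(-B)\leq0$, which contradicts $L<a_*$.
\end{proof}

\end{document}
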